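\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}

\DeclareMathOperator{\ext}{ext}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\al}{\alpha}

\begin{document}

\title{Proficient simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guralnick, Kantor, Kassabov and Lubotzky conjectured that the universal cover of every finite simple group has a profinite presentation with $2$ generators and $2$ relations. We prove this for all alternating groups, and for all groups of Lie type apart from an explicit list of twenty groups. With five further exceptions we also prove their stronger conjecture that $\dim H^2(G,M)\le\dim M$ for these covers $G$. All symmetric groups of degree at least $5$ and their double covers are proficient as well.
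\end{abstract}

\maketitle

\section{Introduction}

Suppose that a finite group $G$ is the quotient of a free profinite group of rank $d$ by the closed normal subgroup generated by $r$ elements. Then $r-d$ is at least the rank of the Schur multiplier of $G$. Following \cite{GrK}, $G$ is called \emph{proficient} if equality can be attained.

Let $S$ be a finite nonabelian simple group, with universal cover $\tilde S$. By Lubotzky's formula for the number of profinite relations \cite{Lu}, $\tilde S$ is proficient exactly when it has a profinite presentation with $2$ generators and $2$ relations, and exactly when
\begin{equation}\label{crit}
\dim H^2(\tilde S,M)-\dim H^1(\tilde S,M)\le\dim M
\end{equation}
for all primes $p$ and all nontrivial irreducible $\F_p\tilde S$-modules $M$. In that case every quotient of $\tilde S$ is proficient. Guralnick, Kantor, Kassabov and Lubotzky \cite[\S1]{GKKL} proposed the following.

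\begin{conjecture}\label{conj}
Let $S$ be a finite nonabelian simple group.
\begin{enumerate}
\item[\rm(a)] $S$ and $\tilde S$ are proficient.
\item[\rm(b)] $\dim H^2(\tilde S,M)\le\dim M$ for every prime $p$ and every $\F_p\tilde S$-module $M$.
\end{enumerate}
\end{conjecture}

They had proved (b) with $17.5\dim M$ in place of $\dim M$ \cite{GKKL1}. The conjecture itself was known for the Suzuki groups \cite{Wil} and for $\SL(2,q)$ \cite{GKKL1}, and (a) was checked by computer for all $S$ of order less than $10^5$ \cite{CHRR}. The main theorem of \cite{GKKL} shows that $A_n$, $S_n$ and their double covers are proficient when $n-2$ is a prime congruent to $3$ mod $4$. It also treats some further symmetric groups, and $\PSL(3,q)$ and $\PSL(4,q)$ for certain $q$. Bounds of the type (b) for algebraic groups, with consequences for finite Chevalley groups under restrictions on the field, are in \cite{B+}.

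We reduce the conjecture to the sporadic groups and the following twenty groups:
\begin{equation}\label{list}
\begin{gathered}
\Sp(6,2),\ \Sp(8,2),\ \Omega^+(8,2),\ \Omega^-(8,2),\ \PSU(6,2),\ \PSU(9,2),\\
F_4(2),\ {}^2E_6(2),\ {}^2F_4(2)',\ \PSU(4,3),\ \mathrm{PSp}(6,3),\ \mathrm{PSp}(8,3),\ \Omega(7,3),\\
\Omega(9,3),\ \mathrm P\Omega^+(8,3),\ G_2(3),\ \PSU(5,4),\ \PSU(3,8),\ {}^2F_4(8),\ {}^2G_2(27).
\end{gathered}
\end{equation}

\begin{theorem}\label{main}
Let $S$ be a finite nonabelian simple group that is neither sporadic nor listed in {\rm(\ref{list})}.
\begin{enumerate}
\item[\rm(a)] $\tilde S$ has a profinite presentation with $2$ generators and $2$ relations, and all of its quotients are proficient.
\item[\rm(b)] If $S$ is not $A_6$, $A_7$, $\PSL(3,4)$, $\mathrm{Sz}(8)$ or $G_2(4)$, then $\dim H^2(\tilde S,M)\le\dim M$ for every finite-dimensional $\tilde S$-module $M$ over any field.
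\end{enumerate}
\end{theorem}

Part (a) covers every simple group $A_n$ or $\PSL(n,q)$, and every group of Lie rank at least $5$. We do not settle the full conjecture: the excluded groups are those that our estimates do not reach. They are not claimed to be counterexamples.

\begin{theorem}\label{sym}
Let $n\ge5$, and let $2S_n$ be either double cover of $S_n$ that is nonsplit over $A_n$. Then $A_n$, $2A_n$, $S_n$ and $2S_n$ are proficient. In particular, $2S_n$ has a profinite presentation with $2$ generators and $2$ relations.
\end{theorem}

\begin{corollary}\label{prod}
Any direct product of finitely many quasisimple groups whose simple quotients are as in Theorem~{\rm\ref{main}} is proficient.
\end{corollary}

Several of our tools have been used before. In \cite{GKKL} a group is obtained from an amalgam of $p'$-groups by adding one relation. We observe that Steinberg's presentation can be arranged in a similar way, in any rank at least $2$. Restricting to a Borel or parabolic subgroup and counting weights goes back to \cite{CPS,Bell}, and is used in \cite{Wil,GKKL1,B+}. The Curtis--Tits presentation is used for related bounds in \cite{GKKL1}. To reach the constant $1$ we count conjugate relations only once, and distribute the others over distinct weight spaces.

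After preliminaries in \S\ref{prel}, we treat alternating groups in \S\ref{alt} and cross characteristic in \S\ref{cross}. The defining characteristic occupies \S\ref{low} (rank at most $2$), \S\ref{high} (higher rank) and \S\ref{two} (the field of order $2$). The results above are deduced in \S\ref{end}.

\section{Cohomology and preliminaries}\label{prel}

Throughout, $k$ is algebraically closed of characteristic $p>0$, and modules are finite-dimensional over $k$. We write $h^i$, $\hom$ and $\ext$ for the dimensions of $H^i$, $\mathrm{Hom}$ and $\mathrm{Ext}^1$. Composition multiplicities are written $[M:V]$, and $m=\dim M$. We study the property
\begin{equation*}
h^2(G,M)\le\dim M\quad\text{for every $kG$-module }M.\tag{$*$}
\end{equation*}
It suffices to check irreducible modules. Restriction to a subgroup of index prime to $p$ is injective, so $(*)$ holds when a Sylow $p$-subgroup is cyclic. A class in $H^2(G,M)$ that vanishes on a subgroup vanishes on all of its conjugates.

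If $R\lhd\Gamma$ acts trivially on $M$, the inflation restriction sequence gives
\begin{equation}\label{inf}
\dim\ker\bigl(H^2(\Gamma/R,M)\to H^2(\Gamma,M)\bigr)\le\hom_\Gamma(R/R',M).
\end{equation}
For quasisimple $G$, Guralnick and Hoffman \cite{GH} proved that
\begin{equation}\label{GH}
h^1(G,M)\le m/2.
\end{equation}
If $p=2$ and the Sylow $2$-subgroups of $G$ are generalized quaternion, then Tate cohomology has period $4$, and so
\begin{equation}\label{per}
h^2(G,M)=h^1(G,M^*).
\end{equation}

Let $P=Q\rtimes L$ with $Q$ a $p$-group, and put $X=H_1(Q,k)$. Applying the Hochschild--Serre spectral sequence to the composition factors $V$ of $M$ gives
\begin{equation}\label{cost}
\begin{gathered}
h^2(P,M)\le\sum_V[M:V]\,c(V),\quad\text{where}\\
c(V)=h^2(L,V)+\ext_L(X,V)+\hom_L(H_2(Q,k),V).
\end{gathered}
\end{equation}
The last term is estimated by the usual comparison with a graded Lie algebra.

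\begin{lemma}\label{lie}
Let $Q=Q_1\ge Q_2\ge\cdots$ be an $L$-invariant series reaching $1$, with elementary abelian quotients and $[Q_i,Q_j]\le Q_{i+j}$. Let $\fq$ be the graded Lie algebra, with scalars extended to $k$.
\begin{enumerate}
\item[\rm(a)] The composition factors of $H_2(Q,k)$, with multiplicity, occur among those of $H_2(\fq)$ and those of $Q/Q'$ (extended to $k$).
\item[\rm(b)] If $\fq$ is generated in degree $1$, then $H_2(Q,k)$ has a natural filtration whose quotients are images of $H_1(\fq)$ and of the homogeneous components of $H_2(\fq)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\F_p$. Write $Q=F/R$ with $F$ free on the set $Q$, and put $E=F'/[F,R]$. Then $H_2(Q,\Z)=\ker(E\to Q')$. Let $E_n$ be generated by the commutators of lifts of elements of $Q_i$ and $Q_j$ with $i+j\ge n$. By the commutator identities and the Hall--Witt identity, $\mathrm{gr}\,E$ is a quotient of $\wedge^2\fq/\partial(\wedge^3\fq)$, compatibly with the maps onto $[\fq,\fq]$.

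The factors of $[\fq,\fq]$ occur in $Q'$, so those of $H_2(Q,\Z)$ occur in $H_2(\fq)$. In case (b) we have $\mathrm{gr}\,Q'=[\fq,\fq]$, so $H_2(\fq)$ maps onto $\mathrm{gr}\,H_2(Q,\Z)$. Now use the universal coefficient theorem.
\end{proof}

Let $\fu$ be the positive part of a Chevalley Lie algebra over $k$, with simple roots $\al_i$. Part (a) below is due to Bendel, Nakano and Pillen \cite{BNP}. For (b), compare Wright \cite{Wr}.

\begin{lemma}\label{H2u}
Exclude type $G_2$. The weights of $H_2(\fu)$ described below have multiplicity one.
\begin{enumerate}
\item[\rm(a)] For odd $p$ the weights are the $\al_j+(1-\langle\al_j,\al_i^\vee\rangle)\al_i$ with $i\ne j$. If $p=3$, there is also an \emph{extra} weight $\al_1+2\al_2+3\al_3$ for a subdiagram $B_3$, and $\al_1+3\al_2+\al_3$ for a subdiagram $C_3$.
\item[\rm(b)] For $p=2$ and a simply laced diagram, each weight is either $2\al_i+\al_j$ with $i,j$ adjacent, or $\delta+\delta'+2(\gamma_1+\dots+\gamma_r)$ for a subdiagram $D_{r+2}$, $r\ge0$, with fork $\delta,\delta'$.
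\end{enumerate}
\end{lemma}

\begin{proof}[Proof of {\rm(b)}]
Denote root vectors by their roots. The space $\wedge^2\fu/\partial(\wedge^3\fu)$ is spanned by the $\al\wedge\beta$ with $\al$ simple. Put $\lambda=\al+\beta$.

If $\lambda$ is a root, the Jacobi relation for $\al,\al',\lambda-\al-\al'$ makes any two such vectors proportional, so $\lambda$ does not occur in $H_2(\fu)$. If $(\al,\beta)=1$, any decomposition of $\beta$ into two positive roots other than $\al$ kills $\al\wedge\beta$. There are $\mathrm{ht}\,\beta-1$ decompositions, so only $\lambda=2\al_i+\al_j$ survives.

If $(\al,\beta)=0$, there is only one spanning vector of weight $\lambda$. It vanishes if $\beta$ is a sum of two positive roots orthogonal to $\al$. Suppose that there is no such decomposition and that $\beta$ is not simple. Choose a simple $\gamma$ such that $\beta-\gamma$ is a root. Then $(\al,\gamma)=-1$, and $\beta_1=\beta-\gamma-\al$ is a positive root orthogonal to $\gamma$. Suppose that $\beta_1=\beta'+\beta''$ with both terms positive and orthogonal to $\gamma$, and say $(\al,\beta')=-1$. Then $\beta=(\beta'+\al+\gamma)+\beta''$ is a forbidden decomposition. So $\lambda_1=\gamma+\beta_1$ has the stated form by induction. Since $(\lambda_1,\al)=-2$, so does $\lambda=\lambda_1+2\al$.
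\end{proof}

\begin{lemma}\label{digits}
Let $c\in\Z/(p^f-1)$ have order $d>1$ and be a sum of $t$ terms $\pm p^a$. Then $f(p-1)\le td$. If $p=2$ and $d\in\{3,5\}$, then $f\le2t$.
\end{lemma}

\begin{proof}
Add up the distances from $p^jc/(p^f-1)$ to $\Z$ for $0\le j<f$. The sum is at least $f/d$ and at most $t/(p-1)$. In the last case the cyclic non-adjacent form of $c$ has period $(0,1)$ or $(0,1,0,-1)$, and this form has minimal weight \cite[Ch.~12]{vL}.
\end{proof}

We use the following known facts about irreducible modules.
\begin{enumerate}
\item[(F1)] For $\SL(2,p^f)$ with $p$ odd we have $\ext\le2$, and $\ext\le1$ if $f\ne2$. There are no self-extensions if $f>1$. Also $h^1\le1$, except for the $4$-dimensional module of $\SL(2,9)$ \cite{AJL}.
\item[(F2)] Let $p=2$ and $f>1$. The irreducible modules of $\SL(2,2^f)$ and $\mathrm{Sz}(2^f)$ are tensor products over sets $I$ of twists of the natural module. For two of them $\ext\le1$, and $\ext=0$ unless the two sets differ in exactly one element \cite{Al,Sin}. For $\SL(2,2^f)$, the tensor square of the Steinberg module $\mathrm{St}$ has head $k\oplus\mathrm{St}$.
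\item[(F3)] For $\SL(3,2)$, $A_6$ and $A_8$ with $p=2$, we have $\ext\le1$ and no self-extensions. For $A_6$, $\ext=0$ between nontrivial irreducible modules. (See \cite{Ben} for the alternating groups.)
\item[(F4)] For the natural module $W$ of $\SL(a,2)$, $a\ge3$, and for $\wedge^2W$, we have $h^2\le1$. For these modules $h^1=1$ if $a=3$, or if $a=4$ and the module is $\wedge^2W$; otherwise $h^1=0$. The natural modules of $\SL(2,4)$ and $\SL(2,8)$ have $h^2\le1$, and that of $\SL(3,3)$ has $h^2\le2$ \cite{Bell}.
\item[(F5)] In the defining characteristic, if $QL$ is a parabolic subgroup and $M$ is irreducible, then $M^Q$ is an irreducible $L$-module \cite{Sm}.
\end{enumerate}

\section{Cohomology of the alternating groups}\label{alt}

For odd $p$, $(*)$ holds for $A_n$ by \cite[\S6]{GKKL1}, and hence for $2A_n$. So let $p=2$. Let $a$ be the lift of order $3$ of a $3$-cycle, and put $y(M)=\frac12\dim[M,a]$.

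\begin{lemma}\label{step}
For even $j\ge8$, the kernel of $H^2(2A_j,M)\to H^2(2A_{j-1},M)$ has dimension at most $y(M)$.
\end{lemma}

\begin{proof}
We use the notation of \cite{Ja}. By Shapiro's lemma the kernel is a quotient of $\mathrm{Ext}^1(S^{(j-1,1)},M)$. So it suffices to prove that $\ext(S^{(j-1,1)},V)\le y(V)$ for irreducible $V$. For $V=k$ the left side is at most $h^1(2A_{j-1},k)+h^2(2A_j,k)=0$. Let $V$ be nontrivial, so that $y(V)\ge1$.

Let $E$ be induced from a nontrivial linear character $\omega$ of $\langle a\rangle\times2A_{j-3}$. This is the restriction of the $S_j$-module induced from $S^{(2,1)}\otimes S^{(j-3)}$. By \cite{JP} it maps onto $S^{(j-1,1)}$, with kernel $R$ filtered by $S^{(j-2,2)}$, $S^{(j-2,1,1)}$ and $S^{(j-3,2,1)}$. Writing $V_\omega$ for the $\omega$-eigenspace of $a$, (\ref{GH}) gives
\[
\ext(S^{(j-1,1)},V)\le\hom(R,V)+h^1(2A_{j-3},V_\omega)\le\hom(R,V)+\lfloor y(V)/2\rfloor.
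\]

For $2$-regular $\lambda$ we have $\hom(S^\lambda,V)\le1$, with equality only for constituents of $D^\lambda$. The nontrivial composition factors of $S^{(j-2,1,1)}$ are those of $S^{(j-2,2)}$, namely $D^{(j-2,2)}$ and $D^{(j-1,1)}$, once each. Hence $\hom(R,V)\le1$ unless $V=D^{(j-2,2)}$. For that module $\hom(R,V)\le2$ and $y(V)=j-4\ge4$. The inequality follows in both cases.
\end{proof}

\begin{theorem}\label{altthm}
$(*)$ holds for $2A_n$, for all $n\ge5$ and all $p$.
\end{theorem}

\begin{proof}
Let $p=2$. If $n\le7$, then $h^2\le m/2$ by (\ref{per}) and (\ref{GH}). The case $n=8$ follows from Lemma~\ref{step}.

Let $n\ge9$, and restrict to $2A_{n-3}$ in three steps. A step of odd index is injective, and at most two steps have even index. So the kernel has dimension at most $2y(M)=\dim[M,a]$. Choose $a$ centralizing $2A_{n-3}$. The image is fixed by $a$, so it lies in $H^2(2A_{n-3},M^a)$. By induction it has dimension at most $\dim M^a$.
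\end{proof}

\section{Cross characteristic}\label{cross}

From now on $G$ is a finite group of Lie type in its simply connected form, and rank means relative rank. In this section $p$ is not the defining characteristic.

\begin{theorem}\label{crossthm}
$(*)$ holds if $G$ is quasisimple of rank at least $2$.
\end{theorem}

\begin{proof}
We may assume that $M$ is irreducible and nontrivial. Consider the group generated by the root subgroups, subject to the commutator relations for non-opposite roots. This is a central extension of $G$ (\cite{St1,St2,Gr}; see \cite[\S2.9]{GLS}).

Project the root system linearly to a plane so that non-proportional roots have independent images. As an open half-plane makes one full turn, it determines a cyclic sequence of positive systems, with unipotent groups $U_1,\dots,U_N$. Each root belongs to a set of consecutive systems. Any two non-opposite roots belong to a common one.

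Let $\Gamma$ be the fundamental group of the cycle of groups with vertex groups $U_j$ and edge groups $U_j\cap U_{j+1}$. Let $t$ be its stable letter, and let $\hat G$ be the quotient by the single relation $t=1$. Each root subgroup has a well-defined image in $\hat G$, and all commutator relations hold there. So $\hat G$ is a central extension of $G$, and $h^2(G,M)\le h^2(\hat G,M)$ by (\ref{inf}).

The vertex and edge groups are $p'$-groups, so $H^2(\Gamma,M)=0$. A second use of (\ref{inf}) gives $h^2(\hat G,M)\le m$.
\end{proof}

In rank $1$, $(*)$ is known in all characteristics for $\SL(2,q)$ with $q\ge4$ \cite[\S7]{GKKL1}, and for $\mathrm{Sz}(q)$ with $q>8$ \cite{Wil}.

\begin{proposition}\label{rank1}
$(*)$ holds for ${}^2G_2(q)$, and for $\SU(3,q)$ if $q\ge3$ and $(q,p)\ne(8,3)$.
\end{proposition}

\begin{proof}
Assume that the Sylow $p$-subgroups are noncyclic. For ${}^2G_2(q)$ this means $p=2$. Apply (\ref{cost}) to $2^3\rtimes7$, for which $H_2(2^3,k)$ is multiplicity free.

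Let $G=\SU(3,q)$, so that $p\mid q+1$. Let $D$ be the diagonal group of order $(q+1)^2$ for an orthonormal basis, and write $D=A\times D_1$ with $A=O_p(D)$. If $p\ge5$, apply (\ref{cost}) to $D.S_3$; again $H_2(A,k)$ is multiplicity free.

If $p=2$, then $\GU(2,q)$ has odd index, so $h^2(G,M)\le\sum_{i\le2}h^i(\SL(2,q),M)$. For $q\ge5$ this is at most $m$, by (\ref{GH}) and (\ref{per}) applied to the composition factors. For $q=3$, the nontrivial irreducible module of $\GU(2,3)$ is induced from a linear character of a subgroup of index $2$. The same estimate for that subgroup gives $h^2\le2$, and for the trivial module it gives $h^2\le1$.

Let $p=3$. If $q=5$, use $3^{1+2}\rtimes Q_8$. By Lemma~\ref{lie}, $H_2(3^{1+2},k)$ consists of at most two copies of the $2$-dimensional irreducible module. So let $q\ge11$. The $3'$-part $s$ of $q+1$ is at least $2$, and we may assume that $M$ is irreducible and nontrivial, with $Z(G)$ acting trivially. We claim that
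\begin{equation}\label{su3}
h^2(G,M)\le\dim M^{D_1}+\dim M^D+\dim(M^*)^D.
\end{equation}

Let $g$ permute the basis cyclically, and put $M_1=M^{D_1}$. Then $H^2(G,M)$ embeds in $H^2(A\langle g\rangle,M_1)$. The group $A\langle g\rangle$ is a quotient of
\[
\Delta=\Z^2\rtimes3=\langle g_1,g_2,g_3\mid g_i^3=g_1g_2g_3=1\rangle
\]
by a cyclic submodule of $\Z^2$. So inflation to $\Delta$ has kernel of dimension at most $\dim M^D$. The images of the $g_i$ are conjugate in $G$, so the image of $H^2(G,M)$ in $\bigoplus H^2(\langle g_i\rangle,M_1)$ has dimension at most $\dim M_1$. An extension of $\Delta$ that splits over each $\langle g_i\rangle$ is determined by the product of the three lifts, taken in the coinvariants $(M_1)_\Delta$. This proves (\ref{su3}).

Let $D_0$ be $D$ or $D_1$, and put $C=D_0\cap Z(\GU(2,q))$. The image $\bar C$ of $C$ in $G/Z(G)$ has order $t=(q+1)/3$ or $t=s$, respectively. It normalizes a unipotent group $U$ of order $q^3$, centralizes $Z(U)$, and is semiregular on the nonzero elements of $U/Z(U)$. Thus $[M^{Z(U)},U]$ is a free $k\bar C$-module.

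The module $[M,Z(U)]$ is a sum of modules $W\otimes E$, with $W$ a Weil module of dimension $q$. Since $W\otimes W^*\cong k[U/Z(U)]$ and $q\equiv-1$ mod $t$, the Hall--Higman argument embeds $W$ in a free $k\bar C$-module of dimension $q+1$. Hence $\dim[M,U]^C\le(q+1)m/(qt)$.

Now $\langle D_0,U\rangle=G$, so $M^{D_0}$ projects injectively into $[M,U]^C$. The right side of (\ref{su3}) is therefore at most $\bigl(\frac{q+1}{qs}+\frac6q\bigr)m$. This is at most $m$, since either $q\ge17$, or $q=11$ and $s=4$.
\end{proof}

\section{Groups of small rank}\label{low}

From now on $G$ is defined over $\F_q$ with $q=p^e$, and $B=TU$ is a Borel subgroup. Characters of $T$ are called weights and are written additively. For a list $\Lambda$ of weights, put $m(\Lambda)=\sum_{\lambda\in\Lambda}\dim M_\lambda$. Then $h^i(B,M)\le m(\Lambda)$, where $\Lambda$ lists the weights of $H_i(U,k)$.

When counting weights we replace $M$ by the sum of its Galois conjugates. Then $\dim M_\lambda$ is invariant under the Weyl group and under $\lambda\mapsto p\lambda$. For twisted groups these operations include $\lambda\mapsto-\lambda$. We have $m(\Lambda)\le m$ whenever they can be used to make the members of $\Lambda$ distinct.

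Let $\tilde U\to U$ be a $T$-equivariant surjection that is bijective on $H_1(-,k)$. Then (\ref{inf}) and the five-term homology sequence give
\begin{equation}\label{coker}
\dim\ker\bigl(H^2(B,M)\to H^2(\tilde U\rtimes T,M)\bigr)\le m(\Lambda),
\end{equation}
where $\Lambda$ lists the weights of the cokernel of $H_2(\tilde U,k)\to H_2(U,k)$.

Leave the Suzuki and Ree groups aside for the moment. For a node $i$ of the relative diagram, let $U_i$ be its root subgroup, $B_i=TU_i$ and $q_i=|U_i/U_i'|$. The weights of $U_i/U_i'$ form the set $\Omega_i=\{p^a\al_i\}$.

The character group of the adjoint torus is $\bigoplus\Z/(q_i-1)$, with basis the $\al_i$, and we use these \emph{coordinates}. Two coordinate vectors give the same weight exactly when their difference lies in a subgroup $Z^*$ of order $|Z(G)|$. For $\SL(N,q)$ and $\SU(N,q)$ the elements of $Z^*$ are $(c,2c,3c,\dots)$, where the order of $c$ divides $(N,q-1)$ or $(N,q+1)$, respectively. For $\SU(2n,q)$ the last coordinate is to be read as $nc/(q+1)$.

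The height filtration of $U$ has as its Lie algebra the sum of $e$ Frobenius twists of $\fu$. So Lemmas \ref{lie} and \ref{H2u}, with the K\"unneth formula, bound $H_2(U,k)$.

\begin{lemma}\label{A2}
\begin{enumerate}
\item[\rm(a)] If $p=2$ and $G=\SL(3,q)$ or $\SU(3,q)$, the weights of $H_2(U,k)$ are among those of $S^2H_1(U,k)$.
\item[\rm(b)] Let $i,j$ be nodes spanning a subgroup $\SL(3,q_i)$, and put $B_{ij}=\langle B_i,B_j\rangle$. The classes in $H^2(B_{ij},M)$ that vanish on $B_i$ and $B_j$ form a space of dimension at most $m(\Lambda_{ij})$. Here $\Lambda_{ij}=\Omega_i+\Omega_j$ for $p=2$, and otherwise
\[
\Lambda_{ij}=\{p^a\al_i+p^b\al_j\mid a\ne b\}\cup\{\pm p^a(\al_i-\al_j)\}.
\]
\item[\rm(c)] For $G=\SL(3,3)$ and a root $\al$, we have $h^2(G,M)\le2\dim M_\al$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use the spectral sequence for $Z(U)\lhd U$. A basis of $H^1(Z(U),k)$ transgresses to the products of disjoint pairs of variables in the polynomial ring $H^*(U/Z(U),k)$. These products have no linear syzygy, so $E_3^{1,1}=0$. The squares span $E_3^{0,2}$, and they have the same weights as the products killed in $E_3^{2,0}$.

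(b) Apply (\ref{coker}) with $\tilde U=U_i*U_j$. The groups $H_2(U_i,k)$ and $H_2(U_j,k)$ split off, and $2\al_i+\al_j$ is conjugate to $\al_j-\al_i$.

(c) Let $M$ be irreducible and $P=Q\rtimes L=3^2\rtimes\mathrm{GL}(2,3)$. The only irreducible $L$-module with nonzero $H^1$ or $H^2$ is $\det$, for which both have dimension $1$. Also $H^1(Q,k)=X^*$ and $H^2(Q,k)=X^*\oplus\det$. Therefore
\[
h^1(L,H^1(Q,M))+h^0(L,H^2(Q,M))\le[M:X\otimes\det]+[M:X]+[M:\det].
\]
The first two terms add up to $\dim M_\al$, and the third is at most $\dim M_\al$. By (F5), $H^2(L,M^Q)=0$ unless $m=3$. That case is covered by (F4).
\end{proof}

\begin{proposition}\label{borel}
$(*)$ holds for $\SL(3,q)$ with $q\ne2,4$, for $\SU(3,q)$ with $q\ne2,8$, and for $\SU(5,q)$ with $q\ne4$. For $\SL(3,4)$, $\SU(4,3)$ and $\SU(5,4)$ we have $h^2(G,M)\le m(\Lambda)$ for a list $\Lambda$ of distinct coordinate vectors, and this remains true for Levi subgroups of these types in larger groups.
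\end{proposition}

\begin{proof}
\emph{$\SL(3,q)$.} Lemma~\ref{A2}(c) covers $q=3$. Since $B_1$ and $B_2$ are conjugate, we can take $\Lambda$ to consist of $\Lambda_{12}$, the $(p^a,0)$, and the $(p^a+p^b,0)$ with $a<b$. These vectors are distinct for $q\ge4$.

Suppose that two of them differ by an element of $Z^*$. Lemma~\ref{digits}, applied to the second coordinate, gives $q\in\{4,7,16\}$. For $q=16$ we cannot have $\pm5\equiv2^a-2^b$ mod $15$. For $q=7$ there are only three weights, and each has an orbit of length at least $3$.

\emph{$\SU(3,q)$.} For $p=2$ the list consists of the $2^a$ and the $2^a+2^b$ with $a<b$. For odd $p$ it consists of the $p^a$, the $p^a+p^b$ with $b\ne a,a+e$, and the $p^a(2+q)$. These are distinct mod $q^2-1$. By Lemma~\ref{digits}, a difference of order $3$ requires $q\in\{2,5,8\}$. For $q=5$ the weights $1,5,7,11$ are distinct mod $8$.

\emph{$\SU(5,q)$, $q\ge3$.} The list consists of
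\begin{itemize}
\item the elements of $\Omega_1\cup\Omega_2$;
\item the sums of two distinct such elements, other than $p^a(1,1)$ and $p^a(0,1+q)$;
\item the multiples by $p^a$ of $(2,1)$, $(1,2)$ and $(0,2+q)$, and also of $(1,2+q)$ if $p=2$.
\end{itemize}
For $p=2$ replace $(2,1)$, $(1,2)$, $(0,2+q)$ by their conjugates $(-2,-1)$, $(-1,-2)$, $(2+q,2+q)$. The expansions in base $p$ then show that all the vectors are distinct.

By Lemma~\ref{digits} for the first coordinate, a difference $(c,2c)$ of order $5$ requires $q=4$ or $9$. If $q=9$, each coordinate needs four terms $\pm3^a$, and only six terms are available.

\emph{$\SU(5,2)$.} Apply (\ref{cost}) to $2^{1+6}\rtimes L$, where $L=3^{1+2}\rtimes\SL(2,3)$. Here $X=W\oplus W^*$ with $\dim W=3$, and $H_2(\fq)$ has factors $\wedge^2W$, $\wedge^2W^*$ and one of dimension $8$. If $Z(L)$ is trivial on $V$, then $c(V)\le1$. Otherwise $\dim V=3$ and $\ext(X,V)\le1$, so $c(V)\le3$.

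\emph{$\SU(4,3)$.} With $\al$ short and $\beta$ long, the list is
\begin{equation}\label{u43}
\al,\ \al,\ 3\al,\ 3\al,\ 4\al,\ \beta,\ 2\al+\beta,\ 6\al+\beta.
\end{equation}
Replace one copy of each repeated weight by its negative.
\end{proof}

\begin{proposition}\label{parab}
$(*)$ holds for $\Sp(4,q)$ with $q\ge3$, for $\SU(4,q)$ with $q\ne3$, for $G_2(q)$ with $q\ge4$, and for all ${}^3D_4(q)$.
\end{proposition}

\begin{proof}
Since $\mathrm{PSp}(4,3)\cong\SU(4,2)$, Theorem~\ref{crossthm} and (\ref{inf}) cover $\Sp(4,3)$ and $\SU(4,2)$. Otherwise use (\ref{cost}) for the following parabolic subgroup. Here $N_i$ is the $i$th twist of the natural module of $L'$, and juxtaposition denotes the tensor product.
\[
\begin{array}{c|c|c|c|c}
G&Q&L'&X_0\text{ for }p=2&\text{factors of }Y_{-1}\text{ for }p=2\\ \hline
\Sp(4,q)&q^3&\SL(2,q)&N_0\text{ over }k&k,\ N_{-1}\\
\SU(4,q)&q^4&\SL(2,q^2)&N_0N_e&2k,\ N_0,\ N_e\\
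G_2(q)&q^{1+4}&\SL(2,q)&N_0N_1&k,\ N_0,\ N_1\\
{}^3D_4(q)&q^{1+8}&\SL(2,q^3)&N_0N_eN_{2e}&3k,\ 2N_i,\ N_iN_j
\end{array}
\]
In the last row $i<j$ range over $\{0,e,2e\}$. The algebra $\fq$ is a sum of $e$ twists, whose first and second homology groups we call $X_a$ and $Y_a$. By Lemma~\ref{lie}(b),
\[
c(V)\le h^2(L,V)+\sum_a\bigl(\ext(X_a,V)+\hom(X_a\oplus Y_a,V)\bigr)+\sum_{a<b}\hom(X_a\otimes X_b,V).
\]

Postpone $G_2(3^e)$. Then $Y_a$ is $\wedge^2X_a$ or $\ker(\wedge^2X_a\to k)$. The module $X_a$ is irreducible, except for $\Sp(4,2^e)$, where it is a nonsplit extension.

The group $Z(L)$ acts on $Q/Q'$ through $\F_q^*$. The image has index $2$ for $\Sp(4,q)$ with $q$ odd and for $\SU(4,q)$ with $q\equiv3$ mod $4$, and is all of $\F_q^*$ otherwise. Let $\nu$ be the character of $Z(L)$ on $V$. The terms involving $h^2$, $X_a$, $Y_a$ and $X_a\otimes X_b$ vanish unless $\nu=0$, $p^a$, $2p^a$ and $p^a+p^b$, respectively. These characters are distinct, apart from $2\cdot2^a=2^{a+1}$ and the cases $\Sp(4,5)$, $\Sp(4,9)$, ${}^3D_4(3)$ and $q\in\{2,4\}$.

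Assume first that we are not in these small cases. We show that $c(V)\le\dim V$. For $\nu=0$ this is $(*)$ for $L'$. A tensor product of two irreducible $L'$-modules is generated by the product of a highest and a lowest weight vector, and for $\Sp(4,2^e)$ the module $X_a\otimes X_b$ is multiplicity free. This settles $\nu=p^a+p^b$. For odd $p$, the module $Y_a$ is a summand of the cyclic module $X_a\otimes X_a$, and (F1) settles $\nu=p^a$.

For $p=2$ and $\nu=2^a$, use the table and (F2). We have $\ext(X_0,k)=0$ and $\hom(Y_{-1},k)\le1$, so $c(V)\le1$ if $\dim V=1$. If $\dim V=2$ we get $c(V)\le2$, and in all other cases $c(V)\le3$.

Now consider the small cases.
\begin{itemize}
\item For $\Sp(4,5)$, the module $Y_0$ has $\nu=0$. It is irreducible of dimension $3$, with $h^2\le1$.
\item For $\Sp(4,9)$, the module $X_0\otimes X_1=\mathrm{St}$ has $\nu=0$. The modules $Y_0$ and $Y_1$ share a character but are irreducible and non-isomorphic.
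\item For ${}^3D_4(3)$, the module $Y_0$ has $\nu=0$ and is a sum of three distinct irreducible modules of dimension $9$. Each has a zero weight. The weights $2\cdot3^a$ and $2(3^a+3^b)$, $a<b$, are distinct and nonzero mod $26$. So each of the three has $h^2\le8$.
\item For ${}^3D_4(2)$ we have $X=\mathrm{St}$ and $\hom(Y_0,V)\le\hom(X\otimes X,V)+h^1(L,V)$. Now (F2) and (F4) give $c(V)\le\dim V$.
\item For $q=4$, the module $X_0\otimes X_1$ has $\nu=0$. It is $\mathrm{St}$ for $\SU(4,4)$ and ${}^3D_4(4)$. For $\Sp(4,4)$ it is multiplicity free with no trivial quotient, and (F4) applies.
\end{itemize}

This leaves $G_2(4)$, where $c(k)\le2$. For nontrivial $V$ the same estimates give $c(V)+h^1(P,V)\le\dim V$, with strict inequality for $V=X_a^*$. Since $h^1-h^0$ is subadditive,
\[
[M:k]\le h^0(P,M)+\sum_{V\ne k}[M:V]\,h^1(P,V).
\]
Let $M$ be irreducible and nontrivial. If $M^P\ne0$, then $M^Q=k$ by (F5), and some $X_a^*$ is a composition factor. So the sum in (\ref{cost}) is again at most $m$.

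Finally let $G=G_2(3^e)$ with $e\ge2$. Here $X_0$ has head $N_1$ and socle $N_0$, and each summand of $\fq$ is the sum of a $3$-dimensional Heisenberg algebra and an abelian algebra. So $Y_0$ has factors $k$ and $N_0N_1$ with $\nu=2$, and $N_1$ with $\nu=3$. In $X_a\otimes X_b$ all multiplicities are at most $2$, and $\hom(X_a\otimes X_b,k)\le1$. Thus $c(V)\le\dim V$ unless $\nu=3^a$. In that case $\dim V$ is even, and $c(V)\le2\dim V$ by (F1). This suffices, because $c(V)=0$ for $\nu=-3^a$ and the $\pm\nu$-eigenspaces of $M$ have equal dimension.
\end{proof}

\begin{proposition}\label{ree}
$(*)$ holds for ${}^2G_2(3^e)$ and ${}^2F_4(2^e)$ when $e\ge5$.
\end{proposition}

\begin{proof}
Let $\theta=p^{(e+1)/2}$, so that $\theta^2\equiv p$ mod $q-1$. Indices are read mod $e$.

For ${}^2G_2(q)$, give the three factors of the central series of $U$ the degrees $1,3,4$. The Lie algebra is a sum of $e$ Heisenberg algebras, whose generators have weights $x_i=\theta^i$ and $y_i=\theta^i+\theta^{i+1}$. The weights of $U/U'$ are the $x_i$. So Lemma~\ref{lie}(a) gives the list
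\[
x_i,\quad 2x_i+y_i,\quad x_i+2y_i,\quad x_i+y_j\ (i\ne j),\quad x_i+x_j,\ y_i+y_j\ (i<j).
\]
In base $3$, each weight occurs at most twice and has digit sum at most $4$. Its negative has digit sum at least $2e-4\ge6$. So the list can be made distinct.

For ${}^2F_4(q)$ take $L=\mathrm{Sz}(q)\times Z$, with $|Z|=q-1$ and $|Q|=q^{10}$. The chief factors $X_0,w,X',z$ of $Q$ have dimensions $4,1,4,1$ over $\F_q$, and $Z$-weights $1,\theta,1+\theta,2+\theta$. Give them the degrees $2,3,5,7$. In the commutator relations, only the terms coming from two short roots of $F_4$ then survive in $\fq$. So $\fq$ is a sum of $e$ twists of the nilradical in $D_4$ with Levi factor $A_1\times A_1$, whose brackets are $[w,X_0]=X'$ and $[X_0,X']=z$.

By the Jacobi relations, the second homology of this nilradical has its factors in
\[
\wedge^2X_0,\qquad X_0\otimes X'-\wedge^2X_0\otimes w-z,\qquad w\otimes X',\qquad w\otimes z.
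\]
Their $Z$-weights are $\theta^2$, $\theta+\theta^2$, $1+\theta^3$ and $\theta^2+\theta^3$. Let $V_i$ be the twist of the natural $\mathrm{Sz}(q)$-module by $\theta^i$. Then $\wedge^2V_0$ has factors $2k,V_1$, and $V_0\otimes V_0$ has factors $4k,2V_1,V_2$.

Add the K\"unneth terms and use (F2). For $\nu=0$ we get $c(V)\le\dim V$. For $\nu\ne0$ we get $c(V)=0$ unless $\nu$ lies in the set $\Sigma$ of residues with one or two binary digits. For $\nu\in\Sigma$ we get $c(V)\le4$ if $\dim V=1$, and $c(V)\le2\le\frac12\dim V$ otherwise. Note that $\Sigma\cap-\Sigma=\emptyset$.

Put $m'=m-\dim M^T$. The weights trivial on $Z$ form a subgroup with four conjugates, which meet pairwise in $0$. One of these conjugates consists of the weights trivial on $T\cap\mathrm{Sz}(q)$. Hence $\dim M^Z\le\dim M^T+m'/4$, and at most $m'/8$ linear factors have $\nu\in\Sigma$. All the factors with $\nu\in\Sigma$ have total dimension at most $m'/2$. Therefore
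\[
h^2(G,M)\le\dim M^T+\tfrac14m'+\tfrac12m'+\tfrac14m'=m.\qedhere
\]
\end{proof}

\section{Amalgamated products and higher rank}\label{high}

Let $G$ have rank $n\ge3$, and assume that $q\ge3$ or that $G$ is unitary. Let $L_i$ and $L_{ij}$ be the standard Levi subgroups containing $T$.

Fix an edge $J$ of the diagram. Take the multiple edge if there is one, the edge containing the short arm in type $E_6$, and the edge containing node $1$ otherwise. Let $\Lambda'$ be the list consisting of
\begin{itemize}
\item the sets $\Omega_i$ for $i\notin J$;
\item the sets $\Omega_i+\Omega_j$ for non-adjacent $i<j$;
\item the twists of the extra weights of Lemma~\ref{H2u}(a), for untwisted $G$ with $p=3$.
\end{itemize}

\begin{lemma}\label{glue}
The classes in $H^2(G,M)$ that vanish on $L_{ij}$ for every edge $ij$ form a space of dimension at most $m(\Lambda')$.
\end{lemma}

\begin{proof}
Let $p$ be odd. Let $\Gamma$ be the tree product of the groups $B_{ij}$, one for each edge, amalgamated along the $B_i$. Let $d_i$ be the valency of $i$. By the Mayer--Vietoris sequence, the classes of $\Gamma$ that vanish on all $B_{ij}$ form a space of dimension at most
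\[
\sum_i(d_i-1)h^1(B_i,M)\le\sum_i(d_i-1)m(\Omega_i)=\sum_{i\notin J}m(\Omega_i).
\]
The equality holds because roots of equal length are conjugate. By (\ref{coker}) and Lemmas \ref{lie}(b) and \ref{H2u}(a), the rest of $\Lambda'$ bounds the kernel of inflation from $B$ to $\Gamma$.

For $p=2$, use instead the tree product $\Gamma$ of the $L_{ij}$ along the $L_i$. The Mayer--Vietoris estimate is the same. By the Curtis--Tits theorem \cite[Theorem~2.9.3]{GLS}, the kernel of $\Gamma\to G$ is normally generated by the kernels $R_{ij}$ of the maps $L_i*_TL_j\to L_{ij}$, for non-adjacent $i,j$.

The coset graph of such a pair is complete bipartite. So $H_1(R_{ij},k)=I_i\otimes I_j$, where $I_i$ is the augmentation submodule of $k[L_i/T]$. By (\ref{inf}) it suffices to generate $I_i$ by weight vectors, one for each weight in $\Omega_i$. Equivalently, we need
\[
\hom(I_i,V)\le\sum_{x\in\Omega_i}\dim V_x\quad\text{for every irreducible $L_i$-module }V.
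\]

The left side is the dimension of the space of cocycles vanishing on $T$. The right side bounds the corresponding dimension for $B_i$. Restriction of these cocycles to $B_i$ is injective unless $V$ is the Steinberg summand of $k[L_i/B_i]$. In that case $V\cong k[U_i]$ as a $T$-module, and the left side is $\dim V^T$. If $U_i$ is abelian this is $2$, and the right side is at least $2$. Otherwise it is $q+2$, and the right side is at least $2q$.
\end{proof}

Let $\Lambda$ consist of $\Lambda'$ and, if $J$ is a multiple edge, the lists $\Lambda_{ij}$ for the edges $ij$ next to $J$. Simple edges of the same root length are conjugate. So Lemmas \ref{glue} and \ref{A2}(b) give
\begin{equation}\label{assemble}
h^2(G,M)\le\dim\mathrm{im}\bigl(H^2(G,M)\to H^2(L_J,M)\bigr)+m(\Lambda).
\end{equation}

Let $X_J$ be the group of weights generated by the $\al_j$ with $j\in J$. The common kernel of these weights is a central $p'$-subgroup of $L_J$, whose fixed space has dimension $m(X_J)$. So Propositions \ref{borel} and \ref{parab} bound the first term of (\ref{assemble}) by $m(X_J)$. For the three special Levi types of Proposition~\ref{borel} this needs that no nonzero element of $Z^*$ is supported on $J$. That holds except for the orthogonal groups of minus type over $\F_3$, which are treated separately.

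\begin{proposition}\label{large}
$(*)$ holds in rank at least $3$ if $q\ge4$, and for $\SU(N,3)$ with $N\ge6$.
\end{proposition}

\begin{proof}
The members of $\Lambda$ are distinct coordinate vectors. Each has a nonzero coordinate outside $J$, and every such coordinate has the form $\pm p^a$. Apart from extra weights, each has at most two nonzero coordinates, both of this form. Only the $\Lambda_{ij}$ contribute negative signs, and only they and the extra weights involve adjacent nodes.

We must show that no $\zeta\ne0$ in $Z^*$ has the form $\lambda-\mu$ with $\lambda\in\Lambda$ and $\mu\in\Lambda\cup X_J$.

\emph{Types $B$, $C$, $D$, ${}^2D$, $E_7$.} Here $q$ is odd, and $(q_i-1)/2$ is not of the form $\pm p^a$ or $p^a-p^b$. If $\zeta$ is not supported on $J$, it has a coordinate $(q_i-1)/2$ outside $J$. This excludes $\mu\in X_J$. In all cases $\zeta$ has such a coordinate at a node where every member of $\Lambda$ has coordinate $0$ or $p^a$. (With a multiple edge, one of the two end nodes serves.) This excludes $\mu\in\Lambda$.

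\emph{Types $E_6$ and ${}^2E_6$.} For $E_6$, the vector $\zeta$ has four coordinates of order $3$, all outside $J$. Each would have to be $\pm p^a$, which forces $q=4$. For ${}^2E_6$ we have $3\mid q+1$, and the last coordinate has order $3$ mod $q^2-1$. By Lemma~\ref{digits} it is not a sum of at most two terms $\pm p^a$.

\emph{Type $A_n$.} Here $\zeta=(c,2c,\dots,-2c,-c)$. Suppose that $c\ne\pm p^a$. Then $\mu\in\Lambda$, and the two end coordinates use up all four available terms. So $2c=0$ and $c=p^a-p^b$, which is impossible. Suppose that $c=\pm p^a$. Then $q-1$ divides $n+1$. If $\mu\in X_J$ the last two coordinates force $n=3$, and otherwise $\zeta$ has at most four nonzero coordinates. This leaves $\SL(4,5)$ and $\SL(6,4)$.

\emph{Unitary type.} Here $c$ is divisible by $q-1$, so both $\lambda$ and $\mu$ lie in $\Lambda$ and involve node $1$. If $2c\ne0$, both also involve node $2$. If $2c=0$, one of them has a negative first coordinate, and again both involve node $2$. So both lie in $\Lambda_{12}$, the rank is $3$, and $3c=0$. Then $3\mid q+1$, and Lemma~\ref{digits} gives a contradiction.

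Three groups remain. For $\SL(4,5)$, replace $X_J$ by the list $\al_1,\pm(\al_1-\al_2)$. With $\al_3$ this gives four members of the orbit of $12$ roots, and the only other weight is $\al_1+\al_3$.

For $\SL(6,4)$ and $E_6(4)$, the sums over non-adjacent nodes are distinguished from all other weights by their norm mod $3$. There are $24$ and $40$ of them, in orbits of length $30$ and $90$. The other weights are distinct.
\end{proof}

\begin{proposition}\label{three}
$(*)$ holds for $q=3$ in rank at least $3$, except possibly in types $B_3$, $B_4$, $C_3$, $C_4$ and $D_4$. It also holds for $\SU(N,2)$ with $N\ge7$ and $N\ne9$.
\end{proposition}

\begin{proof}
We check that no orbit contains more members of the list than its length. Let $q=3$. In the untwisted simply laced types, Lemma~\ref{A2}(c) allows us to replace $X_J$ by two roots.

For the untwisted classical types, reduce the standard Euclidean coordinates mod $2$. Weights in the root lattice become subsets of an $n$-set, or of an $(n+1)$-set for $A_n$. Except in type $C_n$, a subset is identified with its complement. The numbers of members of each size are as follows.
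\[
\begin{array}{c|ccccc}
\text{size}&0&1&2&3&4\\ \hline
A_n&0&0&n&0&\binom{n-1}2\\
D_n&1&0&n&0&\binom{n-1}2-1\\
B_n&1&2&n+1&n-1&\binom{n-2}2\\
C_n&1&0&2n&0&\binom{n-2}2
\end{array}
\]
Comparison with binomial coefficients proves the claim for $A_n$ with $n\ge3$, and for the other rows with $n\ge5$.

For $E_6$, $E_7$ and $E_8$ there are $16$, $22$ and $29$ weights. All are nonzero, and their orbits have length at least $27$, $63$ and $120$, respectively.

For ${}^2E_6$ the only repeated weight is $\al_1+\al_2$, on the two long nodes. Replace one copy by its conjugate $\al_1+\al_2+4\al_3$.

For $F_4$, use the list for $H_2(U,k)$ directly. It has $3$ members in the orbit of long roots, of length $3$, and $10$ members in the orbit of short roots, of length $12$.

For ${}^2D_{n+1}$, weights are pairs $(I;j)$, with $I$ a subset of an $n$-set and $j\in\Z/4$. For even $n$, the pair $(I;j)$ is identified with $(I^c;j+2)$. Restrict first to a simple edge, using Lemma~\ref{A2}(c). Then restrict to $J$, where by (\ref{coker}) the weight $\beta$ can now be omitted from (\ref{u43}). Adding $\Lambda'$ gives the following numbers.
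\[
\begin{array}{c|cccccc}
(|I|;j)&(0;0)&(1;\pm1)&(2;0)&(2;2)&(3;\pm1)&(4;0)\\ \hline
\text{members}&1&4&n&2&2n-4&\binom{n-2}2
\end{array}
\]
These fit into their orbits for all $n\ge3$.

Now let $G=\SU(N,2)$. If $N$ is odd, the coordinate vectors are distinct. If moreover $N\ne9$, any nonzero element of $Z^*$ has at least five nonzero coordinates, and at least four of them lie outside $J$. So the weights are distinct.

If $N=2n\ge8$, the weights are those of $\SL(n,4)$, and $\al_n=0$. The list contains $0$ and $\pm(\al_{n-2}-\al_{n-1})$, which are distinct. It also contains $4n-4\le n(n-1)$ roots, and $4\binom{n-2}2$ sums of two orthogonal roots. The orbit of these sums has length $6\binom n4$, or $30$ if $n=6$. The three kinds of weights have different norms mod $3$.
\end{proof}

\section{The field of order $2$}\label{two}

Let $p=q=2$. The torus is now too small to help. Instead we use Levi subgroups that are direct products, so that the K\"unneth formula separates the terms of (\ref{cost}).

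\begin{lemma}\label{cover}
Let $Q\rtimes L$ be a parabolic subgroup of $G$, and let $\tilde L$ be a central extension of $L$ by an elementary abelian group of order at most $4$. Define $c(V)$ using $\tilde L$ in place of $L$. Suppose that $c(V)\le\dim V$ for all irreducible $V$, and that $c(V)\le\dim V-2$ when $V$ embeds in $X^*$. Then $h^2(G,M)\le m$ for every nontrivial irreducible $M$.

The same holds for $h^1+h^2$ if $h^1(\tilde L,V)+\hom(X,V)$ is added to $c(V)$.
\end{lemma}

\begin{proof}
By (\ref{inf}), passing to $Q\rtimes\tilde L$ costs at most $2\dim M^{QL}$. If this is nonzero, then $M^Q=k$ by (F5). In that case $(M/M^Q)^Q$ is a nonzero submodule of $X^*$.
\end{proof}

Let $K=\SL(a,2)$ with $a\ge3$. Let $W$ be its natural module and $\tilde K$ its universal cover, and put $\tau(V)=h^1(\tilde K,V)+h^2(\tilde K,V)$.

\begin{lemma}\label{data}
Let $V$ be a nontrivial irreducible $K$-module, of dimension $d$.
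\begin{enumerate}
\item[\rm(a)] If $V$ is $W$, $\wedge^2W$ or a dual of these, then $h^2(\tilde K,V)\le1$.
\item[\rm(b)] If $a=4$, then $\tau(V)\le1+3d/4$.
\item[\rm(c)] $\ext_{\tilde K}(W,V)\le1+d/2$. If $a\le4$, then $\ext_{\tilde K}\le1$ for all pairs of irreducible modules.
\item[\rm(d)] If $a\le5$, then $\tau(V)\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\ge5$, part (a) is (F4). For $a=3$ use (\ref{per}). For $a=4$ we have $h^2(\tilde K,W)\le h^2(K,W)+h^1(K,W)\le1$. Also Lemma~\ref{step} and (\ref{per}) give
\[
h^2(2A_8,V)\le h^1(A_7,V^*)+y(V).
\]
For $\wedge^2W$ the right side is $0+1$. In general $h^1(A_7,V^*)\le d/4$ by \cite[Lemma~6.2]{GKKL}, which gives (b).

For $a\le4$, part (c) follows from (F3), since passing to the cover can only add one self-extension. Let $a\ge5$. Then $W$ is a quotient of the permutation module on nonzero vectors. The kernel is generated by one element, fixed by a parabolic subgroup. Hence
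\[
\ext(W,V)\le1+h^1(2^{a-1}\rtimes\SL(a-1,2),V).
\]
The last term is at most $d/2$, by (\ref{GH}) and (F4) applied to the composition factors.

Part (d) is now clear for $a\le4$. For $a=5$ use $2^4\rtimes A_8$. A composition factor $V'$ contributes to $h^1+h^2$ at most
\[
(h^1+h^2)(A_8,V')+\ext(W,V')+2\hom(W,V')+\hom(\wedge^2W,V').
\]
This is at most $\dim V'$ by (a)--(c) and (F4).
\end{proof}

\begin{proposition}\label{twothm}
$(*)$ holds for $\SL(n,2)$, $\Sp(2n,2)$ and $\Omega^\pm(2n,2)$ with $n\ge5$, and for $E_6(2)$, $E_7(2)$ and $E_8(2)$.
\end{proposition}

\begin{proof}
For the linear groups we prove, by induction, the stronger statement $\tau(V)\le\dim V$. Lemma~\ref{data}(d) starts the induction.

Take the stabilizer of an $a$-dimensional subspace, totally singular if there is a form. Then $L=K\times K'$ and $X=W\otimes Y$, as in the following table. Irreducible $K'$-modules are denoted by their dimensions, and the last two columns list composition factors.
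\[
\begin{array}{c|c|c|c|c}
G&K'&Y&Y\otimes Y&\wedge^2Y\\ \hline
\SL(a+3,2)&\SL(3,2)&\mathbf3&\mathbf3+2\cdot\mathbf3^*&\mathbf3^*\\
\Omega^+(2a+6,2)&A_8&\mathbf6&2k+\mathbf6+2\cdot\mathbf{14}&k+\mathbf{14}\\
\Omega^-(2a+4,2)&A_5&\mathbf4&4k+2\cdot\mathbf2+2\cdot\mathbf2'+\mathbf4&2k+\mathbf2+\mathbf2'\\
\Sp(2a+4,2)&S_6&\mathbf4\text{ over }k&5k+3\cdot\mathbf4+2\cdot\mathbf4'&2k+\mathbf4+\mathbf4'
\end{array}
\]
Here $a\ge3$, and $a\ge4$ in the last row. Use $\tilde L=\tilde K\times2K'$ in Lemma~\ref{cover}.

In the last three rows $\fq_2=\wedge^2W$. The form on $Y$ has rank at least $4$, so the Jacobi relations kill $X\wedge\fq_2$. Thus in all rows $H_2(\fq)\subseteq\wedge^2X$. Its factors are those of $\wedge^2W\otimes Y\otimes Y$ and $W\otimes\wedge^2Y$, with one $\wedge^2W$ removed in the last three rows.

Let $V=V_1\otimes V_2$ with $d_i=\dim V_i$. If $V=k$, then $c(V)\le1$.

\emph{Only $V_1$ nontrivial.} Then $c(V)\le\tau(V_1)\le d_1$ unless $V_1$ is $W$ or $\wedge^2W$. For $V_1=W$, the four rows give the bounds $3,3,3,4$, where the first includes $h^1$. For $V_1=\wedge^2W$ they give $2,2,4,6$. These bounds suffice except in the third row with $a=3$. There
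\[
\hom(H_2(\fq),V)\le\hom(\wedge^2X,V)-1+\ext_L(V,V)\le1,
\]
so $c(V)\le2$.

\emph{Only $V_2$ nontrivial.} Then $c(V)=h^2(2K',V_2)+h^1(K,W^*)\hom(Y,V_2)$. This is at most $d_2$, even after adding $h^1(K',V_2)$ in the first row. (For $S_6$ use $h^2(2S_6,V_2)\le h^2(2A_6,V_2)+h^1(A_6,V_2)\le2$.)

\emph{Both nontrivial.} Then $h^2(\tilde L,V)=h^1(K,V_1)h^1(K',V_2)\le d_1/2$, and
\[
\ext(X,V)=\ext(W,V_1)\hom(Y,V_2)+\hom(W,V_1)\ext(Y,V_2).
\]
Here $\ext(Y,V_2)\le1$ in the first three rows, and $\ext(Y,V_2)\le3$ in the last. So we have $c(V)\le d_1/2+2$ if $d_2=2$. We have $c(V)\le d_1+4$ in the first row, including $h^1$, and $c(V)\le d_1+6$ otherwise. The last two bounds are at most $d_1d_2-2$, and Lemma~\ref{cover} applies.

Two classical groups remain. Let $N$ be the projective irreducible module of $S_3$.

For $\Omega^+(10,2)$, use the second row with $a=2$, so that $\tilde L=S_3\times2A_8$. The factors of $H_2(\fq)$ are $k\otimes(k+\mathbf6+2\cdot\mathbf{14})$ and $N\otimes(k+\mathbf{14})$. It has no trivial quotient, because $O^2(L)$ preserves only one alternating form on $X$, up to scalars. So $c(k)=1$ and $c(N\otimes k)\le2$. For nontrivial $V_2$ we get $c(N\otimes V_2)\le3$, and $c(k\otimes V_2)\le\tau(V_2)+2\le d_2$ by Lemma~\ref{data}.

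For $\Sp(10,2)$, use $\tilde L=2A_8\times S_3$ and $X=W\otimes(N\oplus k)$. In degree $2$, the factors of $H_2(\fq)$ are $\wedge^2W\otimes(2k+3N)$ and $W\otimes(k+N)$. The rest is a quotient of $W\otimes\wedge^2W\otimes N$, which is multiplicity free. So $c(V_1\otimes k)$ is at most $1,4,2,5$ for $V_1=k,W,W^*,\wedge^2W$, and at most $\tau(V_1)+1\le d_1$ otherwise. Also $c(k\otimes N)=0$, and $c(V_1\otimes N)\le4$ for all $V_1$. Lemma~\ref{cover} applies to both groups.

For $E_n(2)$, remove the branch node. Then $L=\SL(n-3,2)\times\SL(3,2)\times S_3$ and $X=W\otimes\mathbf3\otimes N$. We pass to the universal covers of the first two factors.

Let $\hat\fq$ be the Lie algebra defined by the quadratic relations of $\fq$, and let $\fu_L$ be the part of $\fu$ belonging to $L$. By Lemma~\ref{H2u}(b), the defining relations of $\fu$ have degree at most $2$ in each simple root. So they hold in $\hat\fq\rtimes\fu_L$, whence $\hat\fq=\fq$ and $H_2(\fq)\subseteq\wedge^2X$. Every factor of $\wedge^2X$ is nontrivial for both linear groups, and has multiplicity at most $4$.

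Let $V=V_1\otimes V_2\otimes V_3$. If $V_1$ and $V_2$ are trivial, then $c(V)\le1$. If exactly one of them, $V_i$, is nontrivial, then $c(V)\le\tau(V_i)$ for $V_3=k$, and $c(V)\le1$ for $V_3=N$. If both are nontrivial, then $c(V)\le d_1/2+4$ for $V_3=k$, and $c(V)\le d_1/2+7$ for $V_3=N$. Again Lemma~\ref{cover} applies.
\end{proof}

\section{Proficient groups and direct products}\label{end}

\begin{proof}[Proof of Theorem~{\rm\ref{main}}]
Let $S$ be as in (b). By the list of Schur multipliers \cite[\S6.1]{GLS}, $\tilde S$ is either $2A_n$ or a simply connected group of Lie type. Here we regard $\SL(3,2)$, $\SU(4,2)$, $\SL(4,2)$, $G_2(2)'$ and ${}^2G_2(3)'$ as $\PSL(2,7)$, $\mathrm{PSp}(4,3)$, $A_8$, $\SU(3,3)$ and $\SL(2,8)$.

Theorem~\ref{altthm} covers $2A_n$. The results of \S\ref{cross} cover $\SL(2,q)$, the Suzuki groups and cross characteristic. In the defining characteristic, Propositions \ref{borel}, \ref{parab}, \ref{ree}, \ref{large}, \ref{three} and \ref{twothm} cover all the remaining groups. This proves (b), and (a) follows for these groups from (\ref{crit}).

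Of the other five groups, $A_6$, $A_7$, $\PSL(3,4)$ and $\mathrm{Sz}(8)$ have efficient universal covers \cite{CHRR}. The group $G_2(4)$ has cyclic multiplier and satisfies $(*)$ for all $p$. So its cover is proficient by \cite[Corollary~5.8]{GKKL}.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{sym}}]
The groups $A_n$ and $2A_n$ are covered by Theorem~\ref{main}(a). The kernel of restriction from $H^2(2S_n,M)$ to $H^2(2A_n,M)$ is zero for odd $p$. For $p=2$ it is a quotient of $H^1(2S_n,M)$. So Theorem~\ref{altthm} gives
\[
h^2(2S_n,M)-h^1(2S_n,M)\le h^2(2A_n,M)\le m.
\]
For $M=k$ the left side is $0$, since $2S_n$ has trivial multiplier. Now \cite{Lu} gives a profinite presentation with $2$ generators and $2$ relations. One more relation kills the center and gives a proficient presentation of $S_n$.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{prod}}]
By Theorem~\ref{main}(a) and \cite[Lemma~3.3]{GKKL}, the product of the universal covers of the factors is proficient. This product is the universal cover of the given group. Adding a minimal generating set of the central kernel to the relations gives a proficient presentation.
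\end{proof}

\end{document}
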